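\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\rH{{\mathrm H}}
\def\CH{\mathrm{CH}}
\def\Gal{\mathrm{Gal}}
\def\Sq{\mathrm{Sq}}
\def\cl{\mathrm{cl}}
\def\res{\mathrm{res}}
\def\tr{\mathrm{tr}}
\def\eps{\varepsilon}

\begin{document}

\title[Real complete intersections]{Stable irrationality of complete intersections over $\bR$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an obstruction to stable rationality of real complete
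intersections of degree divisible by four. For all $r\ge 3$ and $n\ge 3$, it
yields smooth $n$-dimensional intersections of $r$ quadrics whose real locus
is a sphere and which are not stably rational over $\bR$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

This paper concerns stable rationality of smooth real complete intersections,
in arbitrary dimension.

A smooth projective variety that is stably rational over $\bR$ is stably
rational over $\bC$, and its real locus is nonempty and connected. For surfaces
these two conditions imply rationality, by a theorem of Comessatti \cite{Com}.
The same holds for intersections of two quadrics in $\bP^6$ \cite{HKT}. It fails
for threefolds: intermediate Jacobians and their torsors obstruct rationality
of some conic bundles \cite{BW-CG} and intersections of two quadrics \cite{HT},
and the Brauer group obstructs stable rationality of some quadric surface
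bundles \cite{CTP-real}. Neither tool applies to smooth complete intersections
of dimension at least four. Colliot-Th\'el\`ene, Pirutka, and Scavia \cite{CTPS}
ask whether connectedness implies \emph{stable} rationality for simple classes
of varieties, such as intersections of two quadrics or cubics. Their
counterexamples, like those in \cite{BP}, come from specialization, and are
defined over the field of real Puiseux series rather than over $\bR$.

Over $\bC$, a very general complete intersection with an equation of degree at
least four is not stably rational \cite{Hot}, \cite{BBPZ}, \cite{LX}.
Intersections of $r$ quadrics behave differently. Stable irrationality is known
in some cases where the dimension $n$ is small compared to $r$, see
\cite{HPT}, \cite{NO}, \cite{Ott}, but all smooth ones are rational as soon as
\begin{equation}
\label{eqn:range}
n\ge \frac{r(r+1)}{2}-1.
\end{equation}
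In this range, an obstruction over $\bR$ must come from the real structure. For
$r\ge 3$, we are not aware of any earlier example in this range that has
connected real locus and is not stably rational. We show that such examples
exist for every $r\ge 3$ and every $n\ge 3$.

Throughout,
$$
X\subset \bP^N_{\bR}
$$
is a smooth complete intersection of dimension $n$ and degree $d$, with
$$
n\ge 3,\qquad 4\mid d,\qquad X(\bR)\ne\emptyset.
$$
Let $P\subseteq \rH^n(X(\bC),\bQ)$ be its primitive cohomology. We impose two
conditions:
\begin{itemize}
\item[{\bf (E)}] The real locus is \emph{even}: the real line bundle on
$X(\bR)$ defined by $\cO(1)$ is trivial.
\item[{\bf (S)}] The space $P$ contains no nonzero algebraic classes, and every
correspondence in $\CH^n(X\times X)$ acts on $P$ by a \emph{scalar}.
\end{itemize}
Condition {\bf (E)} holds when $X(\bR)$ misses a real hyperplane, or when
$X(\bR)$ is simply connected. Condition {\bf (S)} holds when the Hodge structure
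$P$ has only scalar endomorphisms. In particular, it holds for very general
$X$, except for even-dimensional intersections of two quadrics.

Our results are as follows:
\begin{itemize}
\item If $X$ satisfies {\bf (E)} and {\bf (S)}, then (Proposition~\ref{prop:main})
  \begin{itemize}
  \item $X$ has no decomposition of the diagonal, and is neither stably nor
  retract rational over $\bR$;
  \item $X$ is not stably birational over $\bR$ to any variety of smaller
  dimension.
  \end{itemize}
\item For intersections of $r\ge 3$ quadrics, in each dimension $n\ge 3$
(Corollaries~\ref{coro:quadrics} and~\ref{coro:moduli}):
  \begin{itemize}
  \item a very general one with even real locus is not stably rational over
  $\bR$;
  \item there are such examples with $X(\bR)\simeq S^n$, some of them defined
  over $\bQ$;
  \item those with $X(\bR)\simeq S^n$ have uncountably many stable birational
  types.
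  \end{itemize}
\item In each dimension $n\ge 3$, $100\%$ of the smooth quartic hypersurfaces
over $\bQ$ with nonempty even real locus are not stably rational over $\bR$.
The same is true for intersections of $r\ge 3$ quadrics
(Corollary~\ref{coro:density}).
\end{itemize}
We obtain nothing for cubics, or for varieties that contain a real curve of odd
degree.

The proof uses no degeneration. It has three ingredients:
\begin{itemize}
\item {\em topology}: condition {\bf (E)} forces a relation in the equivariant
cohomology of $X(\bC)$, which ties the hyperplane class to the middle
cohomology;
\item {\em correspondences}: consequently, all eigenvalues of a real
self-correspondence in degrees $0<i<2n$ have the same parity;
\item {\em Wu classes}: a decomposition of the diagonal would make this part of
the cohomology a direct summand in that of an $(n-2)$-fold without real points,
which is excluded by its Euler characteristic modulo $4$.
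\end{itemize}

Several of these ideas have precedents. Passing from a decomposition of the
diagonal to correspondences with $(n-2)$-folds, under a hypothesis like
{\bf (S)}, is due to Voisin \cite{Voi}. The parity arguments are
cohomological relatives of Karpenko's upper motives \cite{Kar} and of Rost's
degree formula \cite{Mer}. Wu relations for varieties without real points were
studied by Benoist and Wittenberg \cite{BW-Wu}. For decompositions of the
diagonal of generic complete intersections, over function fields, see \cite{CL}.

\section{Cohomology}
\label{sect:coho}

Varieties and cycles are defined over $\bR$, unless stated otherwise. Let
$G=\Gal(\bC/\bR)$. For a smooth projective variety $V$, put
$$
\rH^i(V)=\rH^i(V(\bC),\bZ/2),\qquad \rH^i_G(V)=\rH^i_G(V(\bC),\bZ/2),
$$
where the second group is Borel equivariant cohomology. We refer to
\cite[Section 1]{BW-IHC} for the following facts. Let $\omega$ be the generator of
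$\rH^1(G,\bZ/2)$. There is a long exact sequence
\begin{equation}
\label{eqn:rc}
\cdots\to \rH^i_G(V)\xrightarrow{\res}\rH^i(V)\xrightarrow{\tr}
\rH^i_G(V)\xrightarrow{\omega}\rH^{i+1}_G(V)\to\cdots
\end{equation}
The cycle class map $\cl\colon \CH^i(V)\to \rH^{2i}_G(V)$ is compatible with
products, pullbacks, and pushforwards. Thus a correspondence
$\gamma\in\CH^*(V\times W)$ induces maps $\gamma_*$ from the Chow and cohomology
groups of $V$ to those of $W$. They commute with $\cl$ and, by the projection
formula, with all maps in \eqref{eqn:rc}. We write $\gamma^t$ for the transpose,
and $\gamma^*=(\gamma^t)_*$.

\subsection*{Characteristic classes}
Let $\cE$ be an algebraic vector bundle of rank $e$ on $V$, and let
$Y\subseteq V(\bC)\setminus V(\bR)$ be a $G$-stable submanifold. Then $\cE$
descends to a real vector bundle $\cE/G$ of rank $2e$ on $Y/G$, with total
Stiefel--Whitney class
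\begin{equation}
\label{eqn:sw}
w(\cE/G)=\sum_{i=0}^e \cl(c_i(\cE))\,(1+\omega)^{e-i},
\end{equation}
see \cite{Kahn}. Indeed, for $e=1$ we have $w_1=\omega$, since conjugation reverses
the orientation of $\bC$, and $w_2$ is the Euler class. The general case follows
by the splitting principle.

For a closed manifold $M$, the total Wu class $v$ satisfies
$\int_M\Sq(y)=\int_M vy$ and $\Sq(v)=w(M)$. Taking $y=xv^{-1}$ gives
\begin{equation}
\label{eqn:wu}
\int_M \Sq(x)\,w(M)^{-1}=0\quad\text{ for } x\in \rH^i(M,\bZ/2),\quad i<\dim M.
\end{equation}

\begin{lemm}
\label{lemm:pointless}
Let $Z$ be smooth and projective of pure dimension $m$, with
$Z(\bR)=\emptyset$. Put $M=Z(\bC)/G$, so that $\rH^*_G(Z)=\rH^*(M,\bZ/2)$.
\begin{enumerate}
\item For $z\in\CH_0(Z)$, we have $\int_M\cl(z)=\frac12\deg(z) \bmod 2$.
\item For $\varphi\in\CH^m(Z\times Z)$, the maps $\varphi_*$ and $\varphi^*$ are
adjoint for the Poincar\'e pairing of $M$.
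\item The middle Wu class of $M$ has the form
$$
v_m=\sum_{2i\le m}\omega^{m-2i}\,\cl(z_i),\qquad z_i\in\CH^i(Z).
$$
\end{enumerate}
\end{lemm}

\begin{proof}
A closed point of $Z$ has degree $2$ and gives one point of $M$, whence (1). For
(2), both $\int_M\varphi_*(x)\,y$ and $\int_M x\,\varphi^*(y)$ equal the integral
of $\cl(\varphi)\cdot p_1^*x\cdot p_2^*y$ over $(Z\times Z)(\bC)/G$. Finally, $v_m$
is a polynomial in the Stiefel--Whitney classes of $M$, and (3) follows from
\eqref{eqn:sw}, applied to the tangent bundle of $Z$.
\end{proof}

\subsection*{Complete intersections}
We write $h$ for the hyperplane class of $X$, in the Chow ring and in all
cohomology rings. By the Lefschetz theorem, the pair $(\bP^N(\bC),X(\bC))$ is
$n$-connected. We use the following consequences:
\begin{itemize}
\item $\rH^*(X(\bC),\bZ)$ is torsion-free. For $0\le i\le 2n$ and $i\ne n$, it has
rank one in degree $i$ if $i$ is even, and rank zero if $i$ is odd.
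\item For $2j\le n$, the class $h^j$ is indivisible in $\rH^{2j}(X(\bC),\bZ)$.
\item The ring homomorphism
\begin{equation}
\label{eqn:lef}
(\bZ/2)[\omega,h]\to \rH^*_G(X)
\end{equation}
is bijective in degrees $<n$ and injective in degree $n$.
\end{itemize}
Each Chern class $c_i(X)$ is an integer multiple of $h^i$. In particular, the
topological Euler characteristic is divisible by $d$, and
\begin{equation}
\label{eqn:euler}
\chi(X(\bC))\equiv 0\pmod 4.
\end{equation}

\section{Even real loci}
\label{sect:even}

In this section, we assume {\bf (E)}.

\begin{lemm}
\label{lemm:curves}
Every $1$-cycle on $X$ has even degree.
\end{lemm}

\begin{proof}
Let $C$ be the normalization of an integral curve in $X$. Modulo $2$, its degree
is the number of real points in a general hyperplane section. This is the value
of $w_1(\cO(1))$ on the fundamental class of $C(\bR)$, which is zero.
\end{proof}

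\begin{prop}
\label{prop:vanish}
For $1\le j\le (n+1)/2$, we have
$$
\omega^{n+1-2j}h^j=0\quad\text{ in }\quad \rH^{n+1}_G(X).
$$
\end{prop}

\begin{proof}
Put $U=X(\bC)\setminus X(\bR)$. By {\bf (E)}, there is a $G$-equivariant
$C^\infty$-section of $\cO(1)$ on $X(\bC)$ without zeros on $X(\bR)$. Since $G$ acts
freely on $U$, we can perturb it equivariantly so that it is transverse to the
zero section. Its zero locus is then a compact $G$-stable submanifold
$Y\subset U$, with equivariant class $h$. The quotient $M=Y/G$ is a closed
manifold of dimension $2n-2$. We first show that
\begin{equation}
\label{eqn:numbers}
I_k:=\int_M h^k\omega^{2n-2-2k}=0,\qquad 0\le k\le n-1.
\end{equation}

The number $I_{n-1}$ counts, modulo $2$, the $G$-orbits of zeros of a transverse
equivariant section of $\cO(1)^{\oplus (n-1)}$ on $Y$. The manifold $Y$ is
naturally oriented, and the signed number of these zeros is $d$. Conjugate zeros
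have the same sign, because conjugation multiplies the orientations of $Y$ and
of the bundle by the same factor $(-1)^{n-1}$. Hence
$I_{n-1}=d/2\bmod 2=0$.

We continue by descending induction on $k$, computing in the subring of
$\rH^*(M,\bZ/2)$ generated by $\omega$ and $h$. The normal bundle of $M$ in $U/G$ is
$\cO(1)/G$. By \eqref{eqn:sw},
$$
w(M)(1+\omega+h)=\sum_i \cl(c_i(X))(1+\omega)^{n-i},
$$
so that $w(M)\equiv(1+\omega)^{n-1}$ modulo $h$. As $\omega$ and $h$ are the
Stiefel--Whitney classes of a bundle of rank two, we have
$$
\Sq(\omega)=\omega(1+\omega),\qquad \Sq(h)=h(1+\omega+h).
$$
Let $k\le n-2$, and put $l=n-1-k\ge 1$ and $x=h^k\omega^{l-1}$. Then
$\deg x<2n-2$, and
$$
\Sq(x)\,w(M)^{-1}\equiv h^k\omega^{l-1}(1+\omega)^{-1}\pmod{h^{k+1}}.
$$
The component of degree $2n-2$ on the right is $h^k\omega^{2l}$. By
\eqref{eqn:wu}, $I_k$ is a linear combination of $I_{k+1},\ldots,I_{n-1}$. This
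proves \eqref{eqn:numbers}.

Next, $X(\bR)$ has real codimension $n$ in $X(\bC)$, and there is a Gysin sequence
$$
\rH^{n-1}_G(X)\to \rH^{n-1}(U/G,\bZ/2)\to \rH^0(X(\bR),\bZ/2)\to \rH^n_G(X).
$$
The last map is injective. Indeed, $G$ acts by $-1$ on the normal space to
$X(\bR)$ at a point $p$, so the image of a locally constant function $e$ restricts
to $e(p)\,\omega^n$ at $p$. Thus the first map is surjective. By \eqref{eqn:lef},
every class in $\rH^{n-1}(U/G,\bZ/2)$ is a polynomial in $\omega$ and $h$.

Now put $u=\omega^{n+1-2j}h^{j-1}$. The class $uh$ is the image of $u|_M$ under the
pushforward
$$
\rH^{n-1}(M,\bZ/2)\to \rH^{n+1}_c(U/G,\bZ/2)\to \rH^{n+1}_G(X).
$$
By the previous paragraph and \eqref{eqn:numbers}, $\int_M uu'=0$ for all
$u'\in \rH^{n-1}(U/G,\bZ/2)$. By Poincar\'e duality on $U/G$, the image of $u|_M$ in
$\rH^{n+1}_c(U/G,\bZ/2)$ is zero.
\end{proof}

\section{Correspondences}
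\label{sect:corr}

In this section, we assume {\bf (E)} and {\bf (S)}. If $n$ is even, then
{\bf (S)} and the indivisibility of $h^{n/2}$ imply that every algebraic class in
$\rH^n(X(\bC),\bZ)$ is an integer multiple of $h^{n/2}$.

\subsection*{Parity of eigenvalues}
For $f\in\CH^n(X\times X)$, define $a(f)$ and $a_0(f),\ldots,a_n(f)$ by
$$
f_*|_P=a(f)\cdot\mathrm{id},\qquad
f_*(h^j)=a_j(f)\,h^j\quad\text{in } \rH^{2j}(X(\bC),\bQ).
$$
These numbers are integers, since $f_*$ preserves integral cohomology. The maps
$f_*$ and $f^*$ are adjoint for the intersection pairing, so
\begin{equation}
\label{eqn:transpose}
a(f^t)=a(f),\qquad a_j(f^t)=a_{n-j}(f).
\end{equation}

\begin{prop}
\label{prop:cong}
The map $f_*-a(f)$ is nilpotent on $\rH^n(X)$, and
$$
a_1(f)\equiv a_2(f)\equiv\cdots\equiv a_{n-1}(f)\equiv a(f)\pmod 2.
$$
\end{prop}

\begin{proof}
Write $a=a(f)$ and $a_j=a_j(f)$. Suppose that $n=2k$. Since the intersection form
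is unimodular and $h^k$ is indivisible, there is an $x\in \rH^n(X(\bC),\bZ)$ with
$x\cdot h^k=1$. The class $dx-h^k$ is primitive, hence
$$
d\,f_*(x)-a_kh^k=a\,(dx-h^k).
$$
Thus $(a_k-a)h^k$ is divisible by $d$, and $a_k\equiv a\pmod 2$. So for $n$ of
either parity, the characteristic polynomial of $f_*$ on $\rH^n(X(\bC),\bZ)$ is
congruent modulo $2$ to a power of $T-a$. This gives the first claim. By
\eqref{eqn:rc}, the map $f_*-a$ is then also nilpotent on
$$
K:=\tr(\rH^n(X))=\ker\bigl(\omega\colon \rH^n_G(X)\to \rH^{n+1}_G(X)\bigr).
$$

By \eqref{eqn:lef}, the classes
$$
e_j=\omega^{n-2j}h^j\in \rH^n_G(X),\qquad 0\le j<n/2,
$$
are linearly independent. We have $e_j\in K$ for $j\ge 1$, by
Proposition~\ref{prop:vanish}, and $e_0\notin K$, since $X$ has a real point. Let
$1\le j<n/2$. By \eqref{eqn:lef}, the class $f_*(h^j)\in \rH^{2j}_G(X)$ is a
polynomial in $\omega$ and $h$. Applying $\res$ shows that the coefficient of $h^j$
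is $a_j \bmod 2$. Multiplying by $\omega^{n-2j}$, we find
$$
f_*(e_j)=a_je_j+\sum_{i<j}c_{ij}e_i,\qquad c_{ij}\in\bZ/2.
$$
Here $c_{0j}=0$, as $f_*$ preserves $K$. Therefore the $e_j$ with $j\ge 1$ span an
$f_*$-stable subspace of $K$, on which $f_*$ is triangular with diagonal entries
$a_j$. It follows that $a_j\equiv a\pmod 2$ for $1\le j<n/2$. For $n/2<j\le n-1$,
apply this to $f^t$ and use \eqref{eqn:transpose}.
\end{proof}

We denote the common parity by
$$
\eps(f)\in\bZ/2.
$$
It is additive in $f$, and satisfies $\eps(f^t)=\eps(f)$ and $\eps(\Delta_X)=1$.

\subsection*{Varieties without real points}

\begin{prop}
\label{prop:parity}
Let $Z$ be smooth and projective of pure dimension $m=n-2$, with
$Z(\bR)=\emptyset$, and let $\gamma\in\CH^{n-1}(Z\times X)$. Then
$$
\eps(\gamma\circ\gamma^t)=0.
$$
\end{prop}

\begin{proof}
The map $\gamma_*$ raises cohomological degrees by $2$, and $\gamma^*$ lowers them by
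$2$. Put
$$
f=\gamma\circ\gamma^t\in\CH^n(X\times X),\qquad
\varphi=\gamma^t\circ\gamma\in\CH^m(Z\times Z),
$$
and assume that $\eps(f)=1$. Let $M=Z(\bC)/G$. The groups $\rH^*(Z)$ and
$\rH^*_G(Z)$ are finite, so some power $\pi=\varphi^{s}$, with $s\ge 1$, acts as a
projector on both. Put
$$
V^i=\pi_*\rH^i(Z),\qquad E^i=\pi_*\rH^i_G(Z).
$$
We compute the parity of $\dim E^m$ in two ways.

By Proposition~\ref{prop:cong}, $f_*=\gamma_*\gamma^*$ is bijective on $\rH^{i+2}(X)$
for $0\le i\le 2m$. Hence $\gamma^*$ maps $\rH^{i+2}(X)$ isomorphically onto $V^i$.
Writing $\chi$ for the alternating sum of dimensions, we get from
\eqref{eqn:euler} that
$$
\chi(V)=\chi(X(\bC))-2\equiv 2\pmod 4.
$$
Applying $\pi_*$ to \eqref{eqn:rc} gives an exact sequence
$$
\cdots\to E^i\to V^i\to E^i\to E^{i+1}\to\cdots
$$
Thus $\chi(V)=2\chi(E)$, and $\chi(E)$ is odd. Since $\pi^t=\pi$, the projector
$\pi_*$ is self-adjoint, by Lemma~\ref{lemm:pointless}(2). Therefore the Poincar\'e
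pairing of $M$ restricts to perfect pairings $E^i\times E^{2m-i}\to\bZ/2$. We
conclude that $\dim E^m$ is odd.

On the other hand, the class $c=\pi_*(v_m)\in E^m$ satisfies
$$
\int_M x^2=\int_M v_m\,x=\int_M c\,x\qquad\text{for all } x\in E^m.
$$
A nondegenerate symmetric bilinear form of odd rank over $\bZ/2$ has an
orthonormal basis, and $c$ must be the sum of its elements. So $\int_M c^2=1$.
With $z_i$ as in Lemma~\ref{lemm:pointless}(3), write
$$
\pi_*(z_i)=\gamma^*(u_i),\qquad u_i=\gamma_*\varphi_*^{s-1}(z_i)\in\CH^{i+1}(X).
$$
Since squaring is additive modulo $2$, we obtain
\begin{equation}
\label{eqn:sum}
1=\sum_{2i\le m}\int_M\omega^{2m-4i}\,\cl(\gamma^*u_i)^2.
\end{equation}
We show that every term of this sum vanishes.

Let $2i<m$. Then $2i+2<n$, so $\cl(u_i)$ is a polynomial in $\omega$ and $h$. It lies
in $\gamma_*\rH^*_G(Z)$, hence is killed by a power of $\omega$. Restricting to a real
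point of $X$, where $h$ vanishes and $\omega$ is not nilpotent, we see that the
monomial $\omega^{2i+2}$ does not occur in $\cl(u_i)$. Thus $\omega^{2m-4i}\cl(u_i)$ is
a sum of monomials $\omega^lh^j$ with $1\le j<n/2$ and
$$
l+2j=2m-2i+2\ge m+3=n+1.
$$
These are zero by Proposition~\ref{prop:vanish}. Applying $\gamma^*$, we get
$\omega^{2m-4i}\cl(\gamma^*u_i)=0$.

Let $2i=m$. By Lemma~\ref{lemm:pointless}(1), the corresponding term is the
reduction modulo $2$ of
$$
\tfrac12\deg(\gamma^*u_i\cdot\gamma^*u_i)=\tfrac12\deg(u_i\cdot f_*u_i).
$$
The classes of $u_i$ and $f_*u_i$ in $\rH^n(X(\bC),\bZ)$ are integer multiples of
$h^{n/2}$. So this number is a multiple of $d/2$, which is even.

This contradicts \eqref{eqn:sum}.
\end{proof}

\subsection*{Correspondences supported over a divisor}

\begin{prop}
\label{prop:vertical}
If $f\in\CH^n(X\times X)$ is supported on $D\times X$ or on $X\times D$, for a closed
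subset $D\subsetneq X$, then $\eps(f)=0$.
\end{prop}

\begin{proof}
By additivity and transposition, we may assume that $f$ is the class of an
integral subvariety whose image under the first projection is $D\subsetneq X$.
Let $\tilde D$ be a projective resolution of singularities of $D$, with its map
$\iota\colon\tilde D\to X$. The strict transform of the subvariety is a cycle
$g\in\CH_n(\tilde D\times X)$ with $f=(\iota\times\mathrm{id})_*g$. Thus
$$
f_*=g_*\iota^*,\qquad f^*=\iota_*g^*.
$$

Assume that $\eps(f)=1$. Then $\iota_*g^*(h)=a_1(f^t)\,h$ is an odd multiple of $h$.
Since $g^*(h)\in\CH_{n-1}(\tilde D)$, it follows that $\dim\tilde D=n-1$ and
$$
g^*(h)=e\,[\tilde D],\qquad e\text{ odd}.
$$
For a point $p\in\tilde D(\bR)$, the $1$-cycle $g_*(p)$ would have degree $e$, which
is impossible by Lemma~\ref{lemm:curves}. Hence $\tilde D(\bR)=\emptyset$.

Let $Z\subset\tilde D$ be the preimage of a general real hyperplane. By Bertini's
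theorem, it is smooth of pure dimension $n-2$, and it has no real points. Let
$\gamma\in\CH^{n-1}(Z\times X)$ be the restriction of $g$. Then
$$
\gamma^*(h)=e\,[Z],\qquad \gamma_*[Z]=g_*\iota^*(h)=a_1(f)\,h.
$$
So $a_1(\gamma\circ\gamma^t)=e\,a_1(f)$ is odd, contrary to
Proposition~\ref{prop:parity}.
\end{proof}

\section{Stable birational types}
\label{sect:main}

Recall that $k\Delta_X$ has a \emph{decomposition} if
\begin{equation}
\label{eqn:dec}
k\Delta_X=X\times z+f\quad\text{ in }\CH^n(X\times X),
\end{equation}
where $z$ is a zero-cycle and $f$ is supported on $D\times X$, for a closed subset
$D\subsetneq X$. This holds with $k=1$ if $X$ is stably or retract rational
\cite[Section 1]{CTP-quartic}. It also holds if there is a dominant rational map
$\bP^n\dashrightarrow X$ of degree $k$, see, e.g., \cite{CL}. The following is our
main result.

\begin{prop}
\label{prop:main}
Let $X$ be a smooth real complete intersection of dimension $n\ge 3$ and of degree
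divisible by $4$, with $X(\bR)\ne\emptyset$. Assume {\bf (E)} and {\bf (S)}.
\begin{enumerate}
\item No odd multiple of $\Delta_X$ has a decomposition. In particular, $X$ is
neither stably nor retract rational over $\bR$, and every dominant rational map
$\bP^n_{\bR}\dashrightarrow X$ has even degree.
\item If a smooth projective variety $X'$ is stably birational to $X$ over $\bR$,
then $\dim X'\ge n$, and $P$ is isomorphic to a Hodge substructure of
$\rH^n(X'(\bC),\bQ)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:vertical}, $\eps$ vanishes on the right side of
\eqref{eqn:dec}. On the left side it equals $k\bmod 2$. This proves (1).

For (2), let $n'=\dim X'$. The graph of a birational map between
$X\times\bP^a$ and $X'\times\bP^b$ and its transpose, composed with constant sections
and projections, give correspondences
$$
\alpha\in\CH_n(X\times X'),\qquad \beta\in\CH_{n'}(X'\times X).
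$$
They induce mutually inverse isomorphisms on $\CH_0$ over every extension of $\bR$
\cite[Example 16.1.11]{Ful}. Applying this to the generic point of $X$, we find
that $\beta\circ\alpha-\Delta_X$ is supported on $D\times X$, for some closed
$D\subsetneq X$. By Proposition~\ref{prop:vertical},
$$
\eps(\beta\circ\alpha)=1.
$$
Thus $\alpha^*\beta^*$ acts on $P$ by an odd integer, and the morphism of Hodge
structures $\beta^*\colon P\to \rH^n(X'(\bC),\bQ)$ is injective.

If $n'<n$, the support of $\beta$ projects to a closed subset $D'\subsetneq X$. Then
$\beta\circ\alpha$ is supported on $X\times D'$, and
Proposition~\ref{prop:vertical} gives $\eps(\beta\circ\alpha)=0$, a contradiction.
\end{proof}

\section{Applications}
\label{sect:appl}

Fix $n\ge 3$ and degrees $d_1,\ldots,d_r\ge 2$ whose product is divisible by $4$. If
$n$ is even, we exclude the multidegree $(2,2)$. Put $N=n+r$. Let $B$ be the open
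subscheme of an affine space over $\bQ$ that parametrizes tuples of forms
$(F_1,\ldots,F_r)$ of these degrees defining a smooth complete intersection
$X_b\subset\bP^N$. We call $b\in B(\bR)$ \emph{very general} if its coordinates are
algebraically independent over $\bQ$. This holds outside a set of measure zero.

\subsection*{Condition {\bf (E)}}
Let $\Omega\subset B(\bR)$ be the set of $b$ such that $X_b(\bR)$ is nonempty and
even. By Ehresmann's theorem, $\Omega$ is a union of connected components of
$B(\bR)$. The following example shows that it is not empty.

\begin{exam}
\label{exam:sphere}
We may assume that $d_1$ is even. Consider the forms
\begin{align*}
F_1&=(x_1^2+\cdots+x_N^2-x_0^2)(x_0^2+\cdots+x_N^2)^{d_1/2-1},\\
F_i&=x_0^{d_i-1}x_i,\qquad i=2,\ldots,r.
\end{align*}
Their common real zeros form a sphere $S^n$ in the chart $x_0\ne0$, and their
differentials are independent along it. Hence all sufficiently small real
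perturbations have real zero locus diffeomorphic to $S^n$ and contained in this
chart. Those that lie in $B$ form a nonempty open subset of $\Omega$.
\end{exam}

\subsection*{Condition {\bf (S)}}
We use two known results:
\begin{itemize}
\item Under our assumptions, $\dim P\ge 3$, and the monodromy group of the family
over $B(\bC)$ is Zariski dense in $\mathrm{Sp}(P)$ for odd $n$, and in
$\mathrm{O}(P)$ for even $n$, see \cite[Section 4.4]{Del} and \cite{Bea}. In
particular, each of its subgroups of finite index acts absolutely irreducibly
on $P$.
\item If $\Pi$ is a quotient of the arithmetic fundamental group of $B$ and is an
$\ell$-adic Lie group, then for all $b\in B(\bQ)$ outside a thin set, the map
$\Gal(\bar\bQ/\bQ)\to\Pi$ defined by $b$ is surjective \cite[Section 10.6]{Ser}.
\end{itemize}
The next argument is standard, cf.\ \cite{Ter}.

\begin{lemm}
\label{lemm:generic}
The variety $X_b$ satisfies {\bf (S)} for very general $b\in B(\bR)$, and for all
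$b\in B(\bQ)$ outside a thin set.
\end{lemm}

\begin{proof}
Let $\Pi\subset\mathrm{GL}(P\otimes\bQ_\ell)$ be the image of the arithmetic
fundamental group of $B$, and let $k=\bQ(b)$. In both cases $\Gal(\bar k/k)$ maps
onto $\Pi$: in the first because $b$ lies over the generic point of $B$, and in the
second by the result just quoted.

Every algebraic class on $X_b$ or on $X_b\times X_b$ comes from a cycle defined over
a finite extension of $k$. So a nonzero algebraic class in $P$ would span a line
stable under an open subgroup of $\Pi$. Such a subgroup contains a subgroup of
finite index of the monodromy group, hence acts absolutely irreducibly. Thus $P$
contains no nonzero algebraic class.

Let $f\in\CH^n(X_b\times X_b)$. For even $n$, the class $f^*(h^{n/2})$ is algebraic,
hence a multiple of $h^{n/2}$. So $f_*$ preserves $P$, for $n$ of either parity. It
commutes with an open subgroup of $\Pi$, and acts on $P$ by a scalar, by Schur's
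lemma.
\end{proof}

\subsection*{Intersections of quadrics}

\begin{coro}
\label{coro:quadrics}
Let $r\ge 3$ and $n\ge 3$. A very general real intersection of $r$ quadrics in
$\bP^{n+r}$ with even real locus is not stably rational over $\bR$. Moreover, there
are smooth intersections of $r$ quadrics $X\subset\bP^{n+r}_{\bQ}$ such that
\begin{itemize}
\item $X(\bR)$ is diffeomorphic to $S^n$,
\item $X_{\bR}$ is not stably birational to any variety of dimension $<n$.
\end{itemize}
In the range \eqref{eqn:range}, all these varieties are rational over $\bC$.
\end{coro}

\begin{proof}
A variety without real points is not stably rational, so the first claim follows
from Proposition~\ref{prop:main} and Lemma~\ref{lemm:generic}. For the second, we
also use Example~\ref{exam:sphere} and the fact that the complement of a thin set
in $B(\bQ)$ is dense in $B(\bR)$.

The last claim is classical; we recall the reason. In the range
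\eqref{eqn:range}, $X_{\bC}$ contains a linear space $\Lambda\simeq\bP^{r-1}$
\cite[Th\'eor\`eme 2.1]{DM}. A general $\bP^r\supset\Lambda$ meets each quadric in
$\Lambda$ and a residual hyperplane. For a general pair $(\Lambda,X_{\bC})$, these $r$
hyperplanes meet in a single point, outside $\Lambda$. Then projection from
$\Lambda$ is a birational map to $\bP^n$. The variety of pairs is irreducible, so the
general member of the family is rational. By \cite{KT}, so is every smooth member.
\end{proof}

\begin{exam}
The smallest case with $r\ge 3$ in the range \eqref{eqn:range} is that of
fivefolds $X\subset\bP^8$ given by
$$
x_1^2+\cdots+x_8^2-x_0^2+q_1=x_0x_2+q_2=x_0x_3+q_3=0.
$$
Let $q_1,q_2,q_3$ be real quadratic forms whose coefficients are sufficiently
small and algebraically independent over $\bQ$. Then $X_{\bC}$ is rational,
$\mathrm{Pic}(X_{\bC})=\bZ h$, and $X(\bR)\simeq S^5$, but $X$ is not stably rational
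over $\bR$.
\end{exam}

\subsection*{Variation and density}
We return to an arbitrary multidegree, as fixed at the start of this section.

\begin{coro}
\label{coro:moduli}
For very general $b\in\Omega$, the set of $b'\in B(\bR)$ such that $X_{b'}$ is stably
birational to $X_b$ over $\bR$ has measure zero. In particular, every nonempty open
subset of $\Omega$ contains uncountably many stable birational types.
\end{coro}

\begin{proof}
For such $b'$, Proposition~\ref{prop:main}(2) embeds the primitive Hodge structure
$P_b$ into $\rH^n(X_{b'}(\bC),\bQ)$, via $\beta^*$. The image lies in $P_{b'}$, since for
even $n$ the class $\beta_*(h^{n/2})$ is algebraic, hence orthogonal to $P_b$.
Comparing dimensions, we get $P_b\simeq P_{b'}$.

On a small ball in $B(\bC)$, the locus where $P_{b'}\simeq P_b$ is a countable union
of fibers of the period map. This map is not constant, as the monodromy group is
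infinite. So its fibers are proper analytic subsets, and they meet $B(\bR)$ in sets
of measure zero.
\end{proof}

\begin{coro}
\label{coro:density}
Among the integral points $b\in\Omega$ with coordinates bounded by $T$ in absolute
value, the proportion of those for which $X_b$ is stably rational over $\bR$ tends
to $0$ as $T\to\infty$.
\end{coro}

\begin{proof}
Let $\nu=\dim B$. The set $\Omega$ is a nonempty open cone, so it contains
$\gg T^{\nu}$ such points. A thin set contains $O(T^{\nu-1/2}\log T)$ of them
\cite[Chapter 13]{Ser}. It remains to apply Lemma~\ref{lemm:generic} and
Proposition~\ref{prop:main}.
\end{proof}

\begin{rema}
Proposition~\ref{prop:main} fails without any one of the hypotheses $4\mid d$,
{\bf (S)}, and {\bf (E)}:
\begin{itemize}
\item An odd-dimensional quadric with real locus $S^n$ satisfies {\bf (E)} and
{\bf (S)}, and is rational.
\item An intersection of two quadrics in $\bP^6$ with real locus $S^4$ has degree
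$4$ and satisfies {\bf (E)}. It is rational, by \cite{HKT}.
\item Let $r\ge 3$. In the range \eqref{eqn:range}, projection from a real
$\bP^{r-1}$ shows that the intersections of $r$ quadrics in some nonempty open
subset of $B(\bR)$ are rational. The very general ones among them satisfy
{\bf (S)}.
\end{itemize}
\end{rema}

\begin{thebibliography}{BBPZ26}

\bibitem[Bea86]{Bea}
A.~Beauville.
Le groupe de monodromie des familles universelles d'hypersurfaces et
d'intersections compl\`etes.
In {\em Complex analysis and algebraic geometry}, Lecture Notes in Math. 1194,
pages 8--18. Springer, 1986.

\bibitem[BP24]{BP}
O.~Benoist and A.~Pirutka.
On the rationality of some real threefolds. Preprint, 2024.

\bibitem[BW20a]{BW-CG}
O.~Benoist and O.~Wittenberg.
The Clemens--Griffiths method over non-closed fields.
{\em Algebr. Geom.}, 7:696--721, 2020.

\bibitem[BW20b]{BW-IHC}
O.~Benoist and O.~Wittenberg.
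On the integral Hodge conjecture for real varieties, I.
{\em Invent. Math.}, 222:1--77, 2020.

\bibitem[BW24]{BW-Wu}
O.~Benoist and O.~Wittenberg.
The Wu relations in real algebraic geometry. arXiv:2405.11603.

\bibitem[BBPZ26]{BBPZ}
Chr.~B\"ohning, H.-Chr.~Graf von Bothmer, A.~Pirutka, and Zh.~Zhang.
Stable irrationality of quartic hypersurfaces. arXiv:2611.15702.

\bibitem[CL17]{CL}
A.~Chatzistamatiou and M.~Levine.
Torsion orders of complete intersections.
{\em Algebra Number Theory}, 11:1779--1835, 2017.

\bibitem[CTP16]{CTP-quartic}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka.
Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable.
{\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 49:371--397, 2016.

\bibitem[CTP24]{CTP-real}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka.
Certaines fibrations en surfaces quadriques r\'eelles. Preprint, 2024.

\bibitem[CTPS25]{CTPS}
J.-L.~Colliot-Th\'el\`ene, A.~Pirutka, and F.~Scavia.
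Vari\'et\'es r\'eelles semi-alg\'ebriquement connexes non stablement rationnelles.
arXiv:2505.21477.

\bibitem[Com12]{Com}
A.~Comessatti.
Fondamenti per la geometria sopra le superficie razionali dal punto di vista
reale. {\em Math. Ann.}, 73:1--72, 1912.

\bibitem[DM98]{DM}
O.~Debarre and L.~Manivel.
Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection
compl\`ete. {\em Math. Ann.}, 312:549--574, 1998.

\bibitem[Del80]{Del}
P.~Deligne.
La conjecture de Weil. II.
{\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[Ful98]{Ful}
W.~Fulton.
{\em Intersection theory}. Springer, second edition, 1998.

\bibitem[HKT22]{HKT}
B.~Hassett, J.~Koll\'ar, and Yu.~Tschinkel.
Rationality of even-dimensional intersections of two real quadrics.
{\em Comment. Math. Helv.}, 97:183--207, 2022.

\bibitem[HPT18]{HPT}
B.~Hassett, A.~Pirutka, and Yu.~Tschinkel.
Intersections of three quadrics in $\bP^7$.
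In {\em Surveys in differential geometry}, volume 22, pages 259--274.
Int. Press, 2018.

\bibitem[HT21]{HT}
B.~Hassett and Yu.~Tschinkel.
Rationality of complete intersections of two quadrics over nonclosed fields.
{\em Enseign. Math.}, 67:1--44, 2021.

\bibitem[Hot26]{Hot}
J.~Hotchkiss.
The rationality problem for hypersurfaces of degree at least five.
arXiv:2610.10509.

\bibitem[Kah87]{Kahn}
B.~Kahn.
Construction de classes de Chern \'equivariantes pour un fibr\'e vectoriel R\'eel.
{\em Comm. Algebra}, 15:695--711, 1987.

\bibitem[Kar13]{Kar}
N.~Karpenko.
Upper motives of algebraic groups and incompressibility of Severi--Brauer
varieties. {\em J. Reine Angew. Math.}, 677:179--198, 2013.

\bibitem[KT19]{KT}
M.~Kontsevich and Yu.~Tschinkel.
Specialization of birational types.
{\em Invent. Math.}, 217:415--432, 2019.

\bibitem[LX26]{LX}
J.~Liang and S.~Xu.
Decompositions of the diagonal of complete intersections in products of
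projective spaces. arXiv:2611.18966.

\bibitem[Mer03]{Mer}
A.~Merkurjev.
Steenrod operations and degree formulas.
{\em J. Reine Angew. Math.}, 565:13--26, 2003.

\bibitem[NO22]{NO}
J.~Nicaise and J.~C.~Ottem.
Tropical degenerations and stable rationality.
{\em Duke Math. J.}, 171:3023--3075, 2022.

\bibitem[Ott26]{Ott}
J.~C.~Ottem.
Very general quartic sixfolds are not stably rational. arXiv:2609.10231.

\bibitem[Ser97]{Ser}
J.-P.~Serre.
{\em Lectures on the Mordell--Weil theorem}. Vieweg, third edition, 1997.

\bibitem[Ter85]{Ter}
T.~Terasoma.
Complete intersections with middle Picard number $1$ defined over $\bQ$.
{\em Math. Z.}, 189:289--296, 1985.

\bibitem[Voi17]{Voi}
C.~Voisin.
On the universal $\CH_0$ group of cubic hypersurfaces.
{\em J. Eur. Math. Soc.}, 19:1619--1653, 2017.

\end{thebibliography}

\end{document}
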